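# Global solutions with vorticity for the free-boundary incompressible Euler equations: stability of spreading drops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a bounded drop of incompressible ideal fluid in vacuum, in any dimension $n\ge2$, without gravity or surface tension. We prove that every affine motion that flattens into a pancake is nonlinearly stable for all positive time under small analytic perturbations of shape and velocity. No symmetry or irrotationality is assumed. We also prove that every analytically embedded $(n-1)$-disc is the asymptotic shape of a stable global solution that has nonvanishing vorticity and satisfies the Taylor sign condition. Finally, we show that the stability estimate is false in general if the perturbation is measured in $C^m$, for any $m$.

## 1. Introduction

Let $B\subset\mathbb R^n$ be the closed unit ball, and write $y=(y',y_n)$ and $\nabla=(\nabla',\partial_n)$. A motion of the drop is a family of embeddings $X(t,\cdot):B\to\mathbb R^n$, with a pressure $p(t,y)$, such that

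$$
X_{tt}+(\nabla X)^{-T}\nabla p=0,\qquad \det\nabla X=1,\qquad p|_{\partial B}=0. \tag{1}
$$

The Eulerian velocity is $u=X_t\circ X^{-1}$. The *Taylor sign condition* says that the outward normal derivative of the pressure is negative on the free surface.

The map $X=A(t)y$ solves (1) exactly when $A$ is a geodesic of $SL(n)$ for the Hilbert–Schmidt metric:

$$
A''=\lambda A^{-T},\qquad \lambda=\frac{\operatorname{tr}(A^{-1}A')^2}{|A^{-1}|^2},\qquad p=\frac\lambda2(1-|y|^2). \tag{2}
$$

These solutions are global. We ask whether the non-affine solutions near them are global too.

### Previous results

- **Local theory.** Problem (1) is locally well posed in Sobolev spaces under the Taylor condition (Lindblad [L], Coutand–Shkoller [CS]). It can be ill posed without that condition (Ebin [E]).
- **Affine drops.** These go back to Dirichlet and Riemann; see [LP] for the history. Their long-time behaviour was studied by Sideris [S], Roberts–Shkoller–Sideris [RSS] and Rosevear–Sottile–Wong [RSW]. The last paper bounds Jacobi fields along straight geodesics, which is linear stability within the affine class. Small perturbations of the stretching ellipse were studied by Pukhnachev [P].
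- **Gases.** Nonlinear stability of expanding affine motions was proved for compressible gases by Hadžić–Jang [HJ] and Shkoller–Sideris [SS]. Those motions expand in every direction, which a liquid cannot do.
- **Global theory for liquids.** The known theorems concern gravity or capillary waves near a flat unbounded surface, without vorticity [W, GMS, IP, AD] or, recently, with two point vortices (Su–Su–Wang [SSW]). For three-dimensional gravity waves with smooth vorticity of size $\epsilon_1$, Ginsberg–Pusateri [GP] obtain the finite lifespan $\epsilon_1^{-1+}$.

To my knowledge, no open set of global solutions was known for a bounded inviscid drop, even in an analytic topology. Nor was one known for any version of the free-boundary incompressible Euler equations with general smooth vorticity.

### Results

Let $|f|_w$ be the supremum of the holomorphic extension of $f$ over $\{z\in\mathbb C^n:\operatorname{dist}(z,B)<w\}$. Real data $(X_0,X_1)$ are *admissible* if

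$$\det\nabla X_0=1,\qquad \operatorname{tr}\big((\nabla X_0)^{-1}\nabla X_1\big)=0.$$

These are just the incompressibility conditions. A solution is *analytic* if, locally in time, $X$ is $C^2$ and $p$ is continuous in some norm $|\cdot|_w$.

**Definition.** An analytic solution $(\bar X,\bar p)$ on $[t_0,\infty)$ is *$w$-stable from time $t_0$* if there are $\delta_0,w',C>0$ with the following property. All admissible data with

$$\delta:=|X_0-\bar X(t_0)|_w+|X_1-\bar X_t(t_0)|_w\le\delta_0$$

generate a unique analytic solution on $[t_0,\infty)$, and

$$
\frac{|X-\bar X|_{w'}}{1+t}+|X_t-\bar X_t|_{w'}+(1+t)^{n+2}|p-\bar p|_{w'}\le C\delta . \tag{3}
$$

Moreover the solution scatters: in the norm $|\cdot|_{w'}$,

$$
X=tV_\infty+Z_\infty+O(t^{-1}),\qquad X_t=V_\infty+O(t^{-2}),\qquad p=O(t^{-n-2}), \tag{4}
$$

where $V_\infty(B)$ is an analytically embedded $(n-1)$-disc.

Let $a_1\ge\dots\ge a_n$ be the singular values of $A$. Call a geodesic a *pancake* if $\liminf_{t\to\infty}a_{n-1}(t)/t>0$.

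**Theorem 1.** *Let $n\ge2$ and $w>0$. For every pancake $A$, the solution $A(t)y$ is $w$-stable from time $0$. If in addition*

$$\operatorname{tr}(A^{-1}A')^2\ge c(1+t)^{n-4}\quad(t\ge0)\quad\text{for some }c>0, \tag{5}$$

*then, for $\delta_0$ small, the perturbed solutions satisfy the Taylor condition for all $t\ge0$.*

*When $n=2$, every geodesic that is unbounded on $[0,\infty)$ is a pancake, and it satisfies (5) if and only if $\lambda(0)>0$.*

Pancakes include the swirling flows with nonzero swirl of [S], and their analogues in [RSW, §5.4] with $n=2m_0+1$. They also include the lines $A(0)(I+tN)$ with $N$ nilpotent of rank $n-1$.

Another example has $A(0)=I$ and $A'(0)=S=\operatorname{diag}(s_i)$, where $\operatorname{tr}S=0$ and $s_1,\dots,s_{n-1}>0$. Here $A$ stays diagonal and $\lambda\geq0$, so $A_{ii}\ge1+s_it$. Rescaling time in Theorem 1 gives the following.

**Corollary.** *Let $v$ be any analytic divergence-free field on $B$, of any size. For all sufficiently large $R$, the round drop with initial velocity $v(y)+RSy$ remains analytic and embedded for all $t\ge0$.*

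The next theorem is not restricted to nearly ellipsoidal drops.

**Theorem 2.** *Let $\Gamma$ be an analytic embedding of the closed unit ball of $\mathbb R^{n-1}$ into $\mathbb R^n$. Let $W:B\to\mathbb R^n$ be analytic, with $\partial_nW(y)$ in the range of $\nabla'\Gamma(y')$.*

1. *There is an analytic solution on some interval $[t_*,\infty)$ with $\bar X=t\Gamma(y')+W(y)+O(t^{-1})$.*
2. *For every $w>0$, it is $w$-stable from every sufficiently large time.*
3. *For every $\Gamma$ one can choose $W$ so that $\bar X$ has nowhere vanishing vorticity, and so that $\bar X$ and its small perturbations satisfy the Taylor condition from that large time on.*

Finitely many derivatives of the data do not suffice for estimate (3).

**Theorem 3.** *Let $n=2$, and let $A$ be a pancake with nonzero vorticity. For no $m$, $C$ and $\delta_0>0$ do all the solutions in Theorem 1 satisfy*

$$
\sup_{t\ge0}\Big(\frac{\|X-Ay\|_\infty}{1+t}+\|X_t-A'y\|_\infty\Big)\le C\,\|(X_0-A(0)y,\;X_1-A'(0)y)\|_{C^m(B)}. \tag{6}
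$$

Theorem 3 rules out the estimate, not global existence for smooth data. That question remains open, as does the case of collapse along two or more axes.

### Method

In [RSW] the rotational degrees of freedom are separated off through two conserved angular momenta, leaving a first-order system for the shape. We use the two momenta to obtain the sharp decay $A''=O(t^{-3})$ along a pancake. We then separate off the relabelling degrees of freedom of the full equation, a step that resembles that reduction, with the volume-preserving diffeomorphisms of $B$ in place of $SO(n)$.

Combined with the projective change of time $\tau=1/t$, familiar from expanding gases [HJ], this gives a first-order system that is *regular at $t=\infty$*. Its pressure equation degenerates there. We solve that equation uniformly by using the classical fact that the Dirichlet problem on an ellipsoid preserves polynomials [KS].

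## 2. Analytic functions on the ball

Let $\mathcal V_k$ be the space of polynomials of degree at most $k$ that are orthogonal in $L^2(B)$ to all polynomials of lower degree. Let $\pi_k$ be the orthogonal projection onto $\mathcal V_k$. For $0<\sigma\le1$ and $s\in\{0,1,2\}$, let $\mathcal A^s_\sigma$ be the Banach space with norm

$$\|f\|_{\sigma,s}=\sum_{k\ge0}e^{\sigma k}(1+k)^{n+s}\|\pi_kf\|_{L^2}.$$

All constants below are uniform for $\sigma$ in compact subsets of $(0,1]$.

We use Bernstein's approximation theorem on the ball (see [BG]) in the following form. For each $w$ there is $\sigma$ with $\|f\|_{\sigma,2}\le C|f|_w$. For each $\sigma$ there is $w$ with $|f|_w\le C\|f\|_{\sigma,0}$.

**Lemma 4.**

(a) *Suppose a linear map on polynomials has $L^2$ norm at most $a$ and raises degrees by at most $d\ge0$. Then its norm on $\mathcal A^s_\sigma$ is at most $Cae^{\sigma d}(1+d)^{n+s}$.*

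(b) $\|fg\|_{\sigma,s}\le C\|f\|_{\sigma,s}\|g\|_{\sigma,s}$.

(c) $\|\nabla f\|_{\sigma,s}\le C\|f\|_{\sigma,s+1}$, *and* $\|f\|_{\sigma',s+1}\le(\sigma-\sigma')^{-1}\|f\|_{\sigma,s}$ *for* $\sigma'<\sigma$.

(d) *If $\deg P\le k$, then $\|P\|_{\sigma,1}\le Ce^{\sigma k}(1+k)^n\|P\|_{H^1}$.*

*Proof.* If $\deg P\le k$, summing a geometric series gives

$$\|P\|_{\sigma,s}\le Ce^{\sigma k}(1+k)^{n+s}\|P\|_{L^2}. \tag{7}$$

Applying this to the image of each $\pi_kf$ proves (a).

Markov's inequality $\|\nabla P\|_\infty\le k^2\|P\|_\infty$ shows that $|P|\ge\frac12\|P\|_\infty$ on a set of measure at least $c(1+k)^{-2n}$. Hence $\|P\|_\infty\le C(1+k)^n\|P\|_{L^2}$. To prove (b), apply (7) to each product $\pi_jf\,\pi_kg$, with the factor of lower degree in $L^\infty$.

If $P\in\mathcal V_k$, then $y\cdot\nabla P-kP$ has lower degree, so

$$\int_{\partial B}P^2=\int_B\operatorname{div}(yP^2)=(n+2k)\|P\|_{L^2}^2.$$

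For $Q\in\mathcal V_j$ with $j<k$, we have $\int_BQ\,\partial_iP=\int_{\partial B}PQy_i$. Therefore $\|\pi_j\partial_iP\|_{L^2}\le(n+2k)\|P\|_{L^2}$. Summing over $j<k$ gives the first part of (c). The second follows from $(1+k)e^{-hk}\le1/h$ for $0<h\le1$.

The operator $-\operatorname{div}((I-y\otimes y)\nabla)$ is symmetric on polynomials, because $(I-y\otimes y)y=0$ on $\partial B$. It multiplies a polynomial of degree $j$ by $j(j+n)$, up to terms of lower degree. So $\mathcal V_j$ is an eigenspace, and $j(j+n)\|\pi_jP\|_{L^2}^2\le\|\nabla P\|_{L^2}^2$. This gives (d). ∎

We also use the abstract Cauchy–Kovalevskaya theorem of Nirenberg and Nishida [N].

**Lemma 5.** *Let $\mathcal E_\sigma$, $\sigma_1-h\le\sigma\le\sigma_1$, be a scale of Banach spaces with norms increasing in $\sigma$. Let $t$ range over a compact interval containing $t_0$. For $\sigma'<\sigma$, suppose $G(t,U)$ is continuous from $\{\|U\|_\sigma<r\}$ to $\mathcal E_{\sigma'}$, jointly in $(t,U)$, and*

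$$\|G(t,U)-G(t,\tilde U)\|_{\sigma'}\le\frac{L}{\sigma-\sigma'}\|U-\tilde U\|_\sigma .$$

*If $\|U_0\|_{\sigma_1}<r/2$, then $U_t=G(t,U)$, $U(t_0)=U_0$ has a unique local solution.*

*If also $G(t,0)=0$, the solution exists for $|t-t_0|\le c_0h/L$ and satisfies $\|U(t)\|_{\sigma_1-h}\le2\|U_0\|_{\sigma_1}$. Here $c_0$ is an absolute constant.*

For the last assertion, put $U=U_0+\|U_0\|_{\sigma_1}\tilde U$, and rescale $\sigma$ by $h$ and $t$ by $h/L$. All the constants in Nishida's theorem then equal $1$.

## 3. A uniform pressure estimate

For $0\le\varepsilon\le1$, put

$$\nabla_\varepsilon=(\varepsilon\nabla',\partial_n),\qquad \operatorname{div}_\varepsilon=\nabla_\varepsilon\cdot,\qquad \Delta_\varepsilon=\operatorname{div}_\varepsilon\nabla_\varepsilon .$$

If $q|_{\partial B}=0$, then $\|q\|_{L^2}\le2\|\partial_nq\|_{L^2}$. Integration by parts therefore shows that $P\mapsto\Delta_\varepsilon((1-|y|^2)P)$ is injective, hence bijective, on polynomials of degree at most $k$. So the Dirichlet inverse $G_\varepsilon$ of $\Delta_\varepsilon$ preserves polynomials and raises degrees by at most $2$. This holds even for $\varepsilon=0$.

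The same integration by parts shows that $G_\varepsilon$, $\nabla_\varepsilon G_\varepsilon$ and $G_\varepsilon\operatorname{div}_\varepsilon$ have $L^2$ norm at most $4$. It also shows that

$$Q_\varepsilon=\nabla_\varepsilon G_\varepsilon\operatorname{div}_\varepsilon$$

is an orthogonal projection. This projection does not raise degrees.

By Lemma 4(a), these four operators are bounded on $\mathcal A^s_\sigma$ uniformly in $\varepsilon$. By $H^2$ regularity on the ball and Lemma 4(d), $\nabla G_1$ maps $\mathcal A^0_\sigma$ boundedly to $\mathcal A^1_\sigma$.

For an invertible matrix field $M$, put $\nabla_M=M^{-T}\nabla_\varepsilon$ and $\Delta_M=\nabla_M\cdot\nabla_M$. Then

$$
\Delta_Mq=\operatorname{div}_\varepsilon(M^{-1}M^{-T}\nabla_\varepsilon q)-m\cdot\nabla_Mq,\qquad m_j(M,\varepsilon)=\sum_i(\nabla_\varepsilon)_i(M^{-1})_{ij}. \tag{8}
$$

**Proposition 6.** *Let $M_0$ be real, analytic and invertible on $B$, and suppose $m(M_0,\varepsilon_0)=0$. There is $\sigma_0>0$, with $\sigma_0=1$ if $M_0$ is constant, such that the following holds.*

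*For each compact $I\subset(0,\sigma_0]$ there are $r,C>0$ such that, whenever $\sigma\in I$, $|\varepsilon-\varepsilon_0|<r$ and $\|M-M_0\|_{\sigma,1}<r$, the problem $-\Delta_Mq=f$, $q|_{\partial B}=0$ has a unique solution with*

$$
[q]:=\|q\|_{\sigma,0}+\|\nabla_\varepsilon q\|_{\sigma,0}+\|\partial_n\nabla_\varepsilon q\|_{\sigma,0}+\varepsilon\|\nabla_\varepsilon q\|_{\sigma,1}\le C\|f\|_{\sigma,0}. \tag{9}
$$

*The solution operator is Lipschitz in $M$ for these norms, uniformly in $\varepsilon$. It is continuous in $\varepsilon$ after any decrease of $\sigma$.*

*Proof.* **Step 1: a first-order estimate.** Let $\beta=M_0^{-1}M_0^{-T}$. Choose $\theta>0$ so that $a=\mathrm{Id}-\theta\beta$ has operator norm less than $1$ throughout $B$. Write $a=\sum_{j\ge0}a^{(j)}$, where

$$a^{(0)}=\sum_{k\le N}\pi_ka,\qquad a^{(j)}=\pi_{N+j}a\quad(j\geq1).$$

The norms $\|\pi_ka\|_\infty$ decay exponentially. Taking first $N$ large and then $\sigma_0$ small, we obtain

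$$\varrho:=\sum_j\|a^{(j)}\|_\infty\, e^{2\sigma_0(N+j)}<1.$$

We also arrange that $M_0^{\pm1}$ and $1/\beta_{nn}$ lie in $\mathcal A^1_{\sigma_0}$. If $M_0$ is constant, $N=0$ and $\sigma_0=1$ will do.

Expand $(Q_\varepsilon a)^l$ into words $Q_\varepsilon a^{(j_1)}\cdots Q_\varepsilon a^{(j_l)}$. Such a word has $L^2$ norm at most $\prod_i\|a^{(j_i)}\|_\infty$, and raises degrees by at most $d=\sum_i(N+j_i)$. Apply Lemma 4(a) once to each whole word, and use $(1+d)^{n+1}\le Ce^{\sigma_0d}$. It follows that $(Q_\varepsilon a)^l$ has norm at most $C\varrho^l$ on $\mathcal A^s_\sigma$ for $s=0,1$.

Given a vector field $v$, put $U=\theta\sum_{l\ge0}(Q_\varepsilon a)^lQ_\varepsilon v$. Then $U=Q_\varepsilon(aU+\theta v)$. Hence $U=Q_\varepsilon U$ and $Q_\varepsilon(\beta U)=Q_\varepsilon v$. So $q=G_\varepsilon\operatorname{div}_\varepsilon U$ has $\nabla_\varepsilon q=U$ and satisfies

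$$
\operatorname{div}_\varepsilon(\beta\nabla_\varepsilon q)=\operatorname{div}_\varepsilon v,\qquad q|_{\partial B}=0,\qquad \|q\|_{\sigma,s}+\|\nabla_\varepsilon q\|_{\sigma,s}\le C\|v\|_{\sigma,s}. \tag{10}
$$

The solution is unique by the energy identity.

**Step 2: second derivatives.** Consider $-\operatorname{div}_\varepsilon(\beta\nabla_\varepsilon q)=f$. We have

$$f=\operatorname{div}_\varepsilon(\nabla_\varepsilon G_\varepsilon f),\qquad \varepsilon f=\operatorname{div}_\varepsilon(\nabla'G_1f,\ \varepsilon\partial_nG_1f).$$

Use (10) with $s=0$ for the first identity and $s=1$ for the second. This bounds every term of $[q]$ except the third.

In particular $U=\nabla_\varepsilon q$ has $\varepsilon\nabla'U$ bounded in $\mathcal A^0_\sigma$, and so is $\partial_nU'=\varepsilon\nabla'U_n$. The equation expresses $\beta_{nn}\partial_nU_n$ in terms of these quantities, $U$ and $f$. Dividing by $\beta_{nn}$ proves (9) for this operator.

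**Step 3: perturbation.** By a Neumann series, $M^{-1}$ is a Lipschitz function of $M$ near $M_0$ in $\mathcal A^1_\sigma$. Thus $\|m\|_{\sigma,0}\le Cr$, and (8) gives

$$\|\Delta_Mq-\operatorname{div}_\varepsilon(\beta\nabla_\varepsilon q)\|_{\sigma,0}\le Cr[q].$$

For small $r$, another Neumann series gives (9), uniqueness and Lipschitz dependence.

Finally, the difference of the solutions for $\varepsilon$ and $\varepsilon'$ solves the same problem with a right side of size $O(|\varepsilon-\varepsilon'|)$ in $\mathcal A^0_{\sigma'}$, for any $\sigma'<\sigma$. This gives continuity in $\varepsilon$. ∎

## 4. A system that is regular at infinite time

Set

$$\tau=1/t,\qquad \varepsilon=\tau^n,\qquad Y(\tau,y)=\tau X(1/\tau,y).$$

Then $Y_\tau=X-tX_t$ and $Y_{\tau\tau}=t^3X_{tt}$. So (1) becomes

$$Y_{\tau\tau}+(\nabla Y)^{-T}\nabla(t^2p)=0,\qquad\det\nabla Y=\varepsilon,\qquad p|_{\partial B}=0. \tag{11}$$

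Let $\eta(\tau)$ be volume-preserving diffeomorphisms of $B$ with $\eta_\tau=T\circ\eta$, and put $\mathcal D=\partial_\tau+T\cdot\nabla$. Define

$$
F=\nabla(Y\circ\eta^{-1})=(H,\varepsilon b),\qquad M=(H,b),\qquad Z=Y_\tau\circ\eta^{-1},\qquad p=\tau^{n+2}q\circ\eta. \tag{12}
$$

Here $H$ consists of the first $n-1$ columns of $F$. For a solution of (11),

$$\mathcal DF=\nabla Z-F\nabla T,\qquad \mathcal DZ=-\nabla_Mq,\qquad \operatorname{tr}(F^{-1}\nabla Z)=n/\tau. \tag{13}$$

Introduce the block decompositions

$$
M^{-1}\nabla Z=\begin{pmatrix}E&\kappa\\ \nu^T&\mu\end{pmatrix},\qquad K:=F^{-1}\nabla Z=\begin{pmatrix}E&\kappa\\ \nu^T/\varepsilon&\mu/\varepsilon\end{pmatrix},
$$

where $\kappa,\nu\in\mathbb R^{n-1}$. Note that $\kappa$ depends only on $M$ and $\partial_nZ$.

**Choice of labels.** We choose $T$ to absorb the shear $\kappa$ at degrees below $1/\varepsilon$. Define

$$\Pi=\sum_k\frac{\pi_k}{1+\varepsilon k},\qquad \Lambda=\sum_k\frac{k\,\pi_k}{1+\varepsilon k},$$

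so that $\mathrm{Id}-\Pi=\varepsilon\Lambda$. Set

$$\chi=G_0\Pi\kappa,\qquad T=(T',T_n)=(\partial_n\chi,\ -\nabla'\!\cdot\chi). \tag{14}$$

Then $\operatorname{div}T=0$ and $\partial_nT'=\Pi\kappa$. Also

$$T\cdot y=\sum_{i<n}(y_i\partial_n-y_n\partial_i)\chi_i=0\quad\text{on }\partial B,$$

because $\chi$ vanishes there. So the flow of $T$ preserves $B$ and its volume.

**The system.** We now treat $U=(M,Z)$ as independent unknowns and consider

$$
\begin{aligned}
\mathcal DH&=\nabla'Z-H\nabla'T'-b\otimes\nabla'(\varepsilon T_n),\\
\mathcal Db&=H\Lambda\kappa-(\operatorname{tr}E+\partial_nT_n)\,b,\\
\mathcal DZ&=-\nabla_Mq,
\end{aligned}\tag{S}
$$

where $T$ is given by (14), $q|_{\partial B}=0$, and

$$-\Delta_Mq=f:=2\nu\cdot\kappa+\tau^{n-2}\big[(n-\tau\operatorname{tr}E)^2-n+\tau^2\operatorname{tr}(E^2)\big]. \tag{15}$$

No negative power of $\tau$ occurs, since $n\ge2$. The constraints are $\det M=1$ and

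$$\mathfrak c:=\mu+\varepsilon\operatorname{tr}E-n\tau^{n-1}=0.$$

**Lemma 7.** *A solution of (11), written in labels satisfying (14), solves (S). Conversely, suppose an analytic solution of (S) on $[0,\tau_1]$ satisfies the constraints at one time, possibly $\tau=0$. Suppose also that at that time $(F\circ\eta)\nabla\eta=\nabla Y$, for some map $Y$ and some volume-preserving diffeomorphism $\eta$ of $B$. Extend $\eta$ and $Y$ by $\eta_\tau=T\circ\eta$ and $Y_\tau=Z\circ\eta$. Then (11) and (12) hold for $\tau>0$.*

*Proof.* Let $\tau>0$. Since $\partial_nZ=H\kappa+\mu b$ and $\varepsilon\Lambda\kappa=\kappa-\partial_nT'$, the first two equations of (S) are equivalent to

$$\mathcal DF=\nabla Z-F\nabla T-\mathfrak c\,b\otimes e_n. \tag{16}$$

Put $d=\mathfrak c/\varepsilon=\operatorname{tr}K-n/\tau$. We have $F^{-1}b=e_n/\varepsilon$ and $\mathcal D\nabla Z=-\nabla\nabla_Mq-\nabla Z\,\nabla T$. Hence

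$$\mathcal D\operatorname{tr}K=-\operatorname{tr}(K^2)+dK_{nn}-\varepsilon^{-1}\Delta_Mq. \tag{17}$$

The definition of $f$ can be written as

$$f/\varepsilon=\operatorname{tr}(K^2)-K_{nn}^2+(K_{nn}-d)^2-n/\tau^2. \tag{18}$$

For a solution of (11) we have $d=0$. Then (13), (17) and (18) give (S) and (15).

Conversely, for a solution of (S), (17) and (18) give

$$\mathcal Dd=-d(K_{nn}-d)=-d\,(n/\tau-\operatorname{tr}E).$$

This says that $\mathcal D\mathfrak c=(\operatorname{tr}E)\,\mathfrak c$, which is regular at $\tau=0$. So $\mathfrak c\equiv0$.

Now (16) gives $\mathcal D\det M=0$ and $\partial_\tau[(F\circ\eta)\nabla\eta]=\nabla(Z\circ\eta)$. Thus $\nabla Y=(F\circ\eta)\nabla\eta$ at all times, and $\det\nabla Y=\varepsilon$. The last equation of (S) is the momentum equation in (11). ∎

Let $\mathcal E_\sigma$ be the space with norm

$$\|U\|_\sigma=\|M\|_{\sigma,1}+\|Z\|_{\sigma,1}+\|\partial_nZ\|_{\sigma,1}.$$

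**Lemma 8.** *Let $U_0=(M_0,Z_0)$ be analytic, with $M_0=(\nabla'\Gamma(y'),b_0(y))$ and $\det M_0=1$. For every sufficiently small $\sigma_1$ there are $r,L>0$ such that (S) satisfies the continuity and Lipschitz hypotheses of Lemma 5 for*

$$\sigma_1/2\le\sigma\le\sigma_1,\qquad \|U-U_0\|_\sigma<r,\qquad 0\le\tau\le r.$$

*Proof.* Define the normal vector $\mathbf n(y')$ by $\mathbf n\cdot v=\det(\nabla'\Gamma,v)$. It is the last row of $M_0^{-1}$ and does not depend on $y_n$. Hence $m(M_0,0)=0$, and Proposition 6 applies with $\varepsilon_0=0$.

Below, membership in a space means that the quantity is a bounded Lipschitz function of $U$ with values in that space, uniformly in $\tau$.

By Lemma 4, $\kappa\in\mathcal A^1_\sigma$ and $E,\nu,f\in\mathcal A^0_\sigma$. From the multipliers defining $\Pi$ and $\Lambda$,

$$\Pi\kappa\in\mathcal A^1_\sigma,\qquad \varepsilon\Pi\kappa\in\mathcal A^2_\sigma,\qquad\Lambda\kappa\in\mathcal A^0_\sigma.$$

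The operators $G_0$ and $\partial_nG_0$ are bounded, and $\partial_nT_n=-\nabla'\cdot T'$. So

$$T',\ \partial_nT',\ \varepsilon T_n\in\mathcal A^1_\sigma,\qquad T_n,\ \partial_nT_n\in\mathcal A^0_\sigma .$$

By (9), $\nabla_Mq$ and $\partial_n\nabla_Mq$ lie in $\mathcal A^0_\sigma$.

Inspecting (S) term by term, we find $M_\tau,Z_\tau\in\mathcal A^0_\sigma$. Likewise

$$\partial_nZ_\tau=-\partial_nT\cdot\nabla Z-T\cdot\nabla\partial_nZ-\partial_n\nabla_Mq\in\mathcal A^0_\sigma .$$

Lemma 4(c) turns these bounds into the required Lipschitz estimate. Continuity in $\tau$, after a decrease of $\sigma$, follows from the multipliers and Proposition 6. ∎

## 5. Stability near infinite time

Call $\bar X$ *regular at infinity* if it arises, as in Lemma 7, from a solution $\bar U$ of (S) on some $[0,\tau_*]$, with analytic relabelling $\bar\eta$. We require that $\bar U$ be continuous in some $\mathcal E_\sigma$, and that $\bar M(0)=M_0=(\nabla'\Gamma,b_0)$ with $\Gamma$ an embedding.

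**Proposition 9.** *If $\bar X$ is regular at infinity and $w>0$, then $\bar X$ is $w$-stable from every sufficiently large time $t_1$. The perturbed solutions satisfy $\|f-\bar f\|_\infty\le C\delta$ for $0\le\tau\le1/t_1$.*

*Proof.* **Flows.** The flow of a field $T$ that is tangent to $\partial B$ and bounded in $\mathcal A^0_\sigma$ extends holomorphically to a fixed complex neighbourhood of $B$. So does its inverse. Indeed, real trajectories stay in $B$, and Gronwall's inequality controls nearby complex ones. The same inequality shows that the flow depends on $T$ in a Lipschitz way.

We can therefore fix a small $\sigma_1$, depending on $w$ but not on $\tau$, such that

$$\|g\circ\bar\eta(\tau)^{-1}\|_{\sigma_1,2}\le C|g|_w\qquad(0\le\tau\le\tau_*).$$

Take $r,L$ from Lemma 8. Let $\tau_1=1/t_1$ be so small that

$$\tau_1\le\min\big(r,\ c_0\sigma_1/(2L)\big),\qquad \|\bar U(\tau)-\bar U(0)\|_{\sigma_1}<r/2\quad\text{on }[0,\tau_1].$$

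**Existence.** Given admissible data at $t_1$, define $U(\tau_1)$ by (12), with $\eta(\tau_1)=\bar\eta(\tau_1)$. The constraints hold, and $\|U(\tau_1)-\bar U(\tau_1)\|_{\sigma_1}\le C(t_1)\delta$.

Apply Lemma 5 to the equation for $U-\bar U$, backwards in $\tau$. For small $\delta$ we get a solution on all of $[0,\tau_1]$, with $\|U-\bar U\|_{\sigma_1/2}\le C\delta$. Consequently $f$, $q$, $T$, $\eta$, $Y$ and $Y_\tau$ differ from their reference values by $O(\delta)$ on a fixed complex neighbourhood. Also $Y_{\tau\tau}=-(\nabla_Mq)\circ\eta$ is bounded there.

Lemma 7 gives a solution of (1) with

$$X=tY,\qquad X_t=Y-\tau Y_\tau,\qquad p=\tau^{n+2}q\circ\eta.$$

This proves (3) and (4), with $V_\infty=Y(0)$ and $Z_\infty=Y_\tau(0)$.

**No self-intersection.** Put $\Psi=Y\circ\eta^{-1}$. Given a small $\theta$ depending only on $M_0$, we may take $\tau_1$ and then $\delta$ so small that $\|M-M_0\|_\infty+\varepsilon\le\theta$.

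Suppose $\Psi(y)=\Psi(z)$ at some $\tau>0$. Integrating $\nabla\Psi=(H,\varepsilon b)$ along the segment from $z$ to $y$ gives

$$|\Gamma(y')-\Gamma(z')|\le C\theta|y'-z'|+C\varepsilon .$$

Since $\Gamma$ is bi-Lipschitz, $|y'-z'|\le C\varepsilon$. So $H$ is constant along the segment up to $O(\theta)$.

Let $\hat M$ be the average of $M$ over the segment. The determinant is linear in the last column, so $\det\hat M=1+O(\theta)$. But $\hat M\,(y'-z',\varepsilon(y_n-z_n))=0$. Hence $y=z$.

At $\tau=0$, the map $\Psi$ depends only on $y'$, and its gradient is close to $\nabla'\Gamma$. So $V_\infty(B)$ is an embedded disc.

**Uniqueness.** For any analytic solution of (1), the pair $F=\nabla X$, $V=X_t$ solves

$$F_t=\nabla V,\qquad V_t=-F^{-T}\nabla p,\qquad -\Delta_Fp=\operatorname{tr}(F^{-1}\nabla V)^2,\qquad p|_{\partial B}=0, \tag{19}$$

where now $\varepsilon=1$. The Piola identity gives $m(F,1)=0$. By Proposition 6, Lemma 5 applies to (19) in $\mathcal A^1_\sigma\times\mathcal A^1_\sigma$ near any given time. This proves uniqueness. ∎

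### Proof of Theorem 2

Take $M_0=(\nabla'\Gamma,\mathbf n/|\mathbf n|^2)$ and $Z_0=W$. Then $\det M_0=1$ and $\mathfrak c(0)=\mathbf n\cdot\partial_nW=0$.

Lemmas 5 and 8 solve (S) forward from $\tau=0$. Apply Lemma 7 with $\eta(0)=\mathrm{id}$ and $Y(0)=\Gamma(y')$. We obtain $Y=\Gamma+\tau W+O(\tau^2)$. Proposition 9, including its embedding argument, now gives parts 1 and 2.

For part 3, take

$$W=y_1\mathbf n/|\mathbf n|+\alpha y_n\partial_1\Gamma$$

with $\alpha>0$ small. At $\tau=0$ we have $\kappa=\alpha e_1$ and $\nu_1=|\mathbf n|+\alpha y_n\,\mathbf n\cdot\partial_1^2\Gamma>0$. Thus $f\ge c>0$ at $\tau=0$. This persists for small $\tau$ and $\delta$.

In Eulerian variables, (15) reads

$$-\Delta_xp=\operatorname{tr}(\nabla_xu)^2=t^{n-4}f, \tag{20}$$

with $f$ evaluated at the corresponding label. Hopf's lemma gives the Taylor condition.

The antisymmetric part of $(\nabla X)^T\nabla X_t$ is, up to a constant factor, the pulled-back vorticity. It is conserved by (1). By (4), it equals the antisymmetric part of $(\nabla W)^T\nabla\Gamma$. Its $(n,1)$ entry is $\frac12\alpha|\partial_1\Gamma|^2\ne0$. ∎

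## 6. Proof of Theorem 1

### Step 1. Decay from the two angular momenta

As in [RSW, §2.6], equation (2) conserves $|A'|$ and the two matrices

$$A^TA'-A'^TA,\qquad A'A^T-AA'^T.$$

At a fixed time, rotate on both sides so that $A=\operatorname{diag}(a_i)$, and write $A'=(v_{ij})$. The conservation laws bound

$$v_{ij},\qquad a_iv_{in}-a_nv_{ni},\qquad a_iv_{ni}-a_nv_{in}.$$

Since $a_n\le1$, we get $|v_{in}|+|v_{ni}|\le C/a_i$ for $i<n$. Incompressibility gives $v_{nn}/a_n=-\sum_{i<n}v_{ii}/a_i$. Therefore

$$|\operatorname{tr}(A^{-1}A')^2|=\Big|\sum_{i,j}\frac{v_{ij}v_{ji}}{a_ia_j}\Big|\le C\big(a_{n-1}^{-2}+a_{n-1}^{-3}a_n^{-1}\big).$$

Using $|A^{-1}|\ge1/a_n$ and $a_na_{n-1}\le1$, we conclude that

$$|A''|\le Ca_{n-1}^{-3}. \tag{21}$$

Now let $n=2$. Then (21) gives the virial inequality $(|A|^2)''\ge2|A'|^2-C|A|^{-2}$. An unbounded geodesic has a time at which $|A|$ is large and nondecreasing. From then on $(|A|^2)''\ge|A'|^2$, so $A$ is a pancake.

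Also, when $n=2$, we have $\operatorname{tr}(A^{-1}A')^2=-2\det A'=\lambda|A|^2$ and $(\det A')'=\lambda\langle A,A'\rangle$. Hence $|A|^2\det A'$ is constant. So (5) is equivalent to $\lambda(0)>0$.

### Step 2. Pancakes are regular at infinity

In this step, primes on $R$, $v$, $O$ and $\varepsilon b$ denote $\tau$-derivatives.

Let $R(\tau)=\tau A(1/\tau)$. By (21), $R''$ is bounded near $\tau=0$. So $R$ extends to a $C^1$ function at $0$, and $R(0)$ has rank $n-1$. Choose a vector $e$ with $\operatorname{adj}R(0)\,e\ne0$, where $\operatorname{adj}$ is the adjugate. For small $\tau\ge0$, define the $C^1$ functions

$$v=\frac{\operatorname{adj}(R)e}{|\operatorname{adj}(R)e|},\qquad b=\frac{e}{|\operatorname{adj}(R)e|}.$$

Since $\det R=\varepsilon$, we have $Rv=\varepsilon b$.

Solve $O'=(v'v^T-vv'^T)O$ in $SO(n)$ with $O(0)e_n=v(0)$. Then $Oe_n=v$. Take $\eta=O^Ty$. In these labels,

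$$F=RO=(H,\varepsilon b),\qquad Z=R'Oy,\qquad T=-O^TO'y=(y_n\hat\kappa,\,-\hat\kappa\cdot y'),$$

where $(\hat\kappa,0)=-O^Tv'$. Moreover

$$\partial_nZ=R'v=(\varepsilon b)'+H\hat\kappa .$$

The vector $(\varepsilon b)'$ is parallel to $b$, so $\kappa=\hat\kappa$.

For spatially constant $\kappa$, (14) gives $\chi=\frac12(|y|^2-1)\kappa$, and hence exactly this field $T$. By Lemma 7, $(M,Z)$ solves (S). It is continuous up to $\tau=0$, with $\det M=1$. Thus $A(t)y$ is regular at infinity, with $\Gamma$ linear.

### Step 3. Bounded time intervals

We must reach any prescribed time $t_1$ while keeping a width of analyticity that does not depend on $t_1$. Fix $\sigma_1$, depending only on $w$, with $\|g\|_{\sigma_1,2}\le C|g|_w$.

Consider (19) near $(A(t),A'(t)y)$, for $0\le t\le t_1$ and $\sigma\in[\sigma_1/2,\sigma_1]$. The matrices $A(t)$ are constant in $y$ and form a compact set. So Proposition 6 applies on this whole range of $\sigma$, with constants depending on $t_1$.

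Because $\varepsilon=1$, estimate (9) shows that $V_t$ is a Lipschitz function of $(F,V)\in\mathcal A^1_\sigma\times\mathcal A^1_\sigma$ with values in $\mathcal A^1_\sigma$. Only the equation $F_t=\nabla V$ loses a derivative.

Take a $\sigma$-interval of small length $h$, and use the norm $\|F\|_{\sigma,1}+h^{-1/2}\|V\|_{\sigma,1}$. The Lipschitz constant of (19) from level $\sigma$ to level $\sigma'$ is then at most

$$\frac{Ch^{1/2}}{\sigma-\sigma'}+Ch^{-1/2}\le\frac{2Ch^{1/2}}{\sigma-\sigma'},$$

with $C$ independent of $h$.

Lemma 5, applied to the difference from the affine solution, advances time by $c\sqrt h$. It lowers $\sigma$ by $h$ and at most doubles the difference. Reaching $t_1$ therefore lowers $\sigma$ by $O(t_1\sqrt h)$ in total. Choose $h$ so that this is less than $\sigma_1/2$, and then choose $\delta_0$ small. We obtain a solution on $[0,t_1]$ that is $C(t_1)\delta$-close to the affine one in $\mathcal A^1_{\sigma_1/2}$.

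System (19) gives $\partial_t\operatorname{tr}(F^{-1}\nabla V)=0$, and so $\det F=1$. Hence $X=X_0+\int_0^tV$ solves (1). It is an embedding because it is $C^1$-close to $A(t)y$.

### Step 4. Conclusion

Choose $w_1$ with $|g|_{w_1}\le C\|g\|_{\sigma_1/2,0}$. This choice does not involve $t_1$. By Step 2 and Proposition 9, there is a time $t_1$ from which $A(t)y$ is $w_1$-stable. Step 3 on $[0,t_1]$ then shows that it is $w$-stable from time $0$.

Under (5), the quantity $\operatorname{tr}(\nabla_xu)^2$ remains positive for small $\delta$. On $[0,t_1]$ this follows from Step 3. Afterwards it follows from (20) and $\|f-\bar f\|_\infty\le C\delta$. Hopf's lemma gives the Taylor condition. ∎

## 7. Proof of Theorem 3

We show that linearised perturbations of frequency $k$ are amplified by $e^{c\sqrt k}$ within time $O(\sqrt k)$.

Let $J$ be rotation by $\pi/2$. Write the two conserved matrices as

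$$A^TA'-A'^TA=\omega J,\qquad A'A^T-AA'^T=\ell J.$$

Here $\omega\ne0$ is the vorticity.

**Linearisation.** Write the variation of $X$ as $Ag$ and that of $p$ as $\dot p$. Linearising $(\nabla X)^TX_{tt}+\nabla p=0$ and the volume constraint gives $\operatorname{div}g=0$ and

$$\partial_t(A^TAg_t)+\omega Jg_t+\nabla(\dot p+\lambda\,g\cdot y)=0.$$

Since $\operatorname{div}g_t=0$, we can write $Jg_t=\nabla\psi$. So if $A^TAg_t$ is a gradient $\nabla\phi$ initially, it remains one. Because $A^TJA=J$, the function $\phi+i\psi$ is holomorphic in $x=Ay$.

Let $\theta$ be the angle on $\partial B$, and put $\rho=g\cdot y$ there. Up to functions of $t$ alone,

$$\phi_t=-\omega\psi-\lambda\rho,\qquad\rho_t=\partial_\theta\psi\qquad\text{on }\partial B. \tag{22}$$

Write $A=e^{\alpha J}\operatorname{diag}(a,a^{-1})e^{\gamma J}$ with $a\ge1$, and set

$$\vartheta=\theta+\gamma,\qquad z=k\operatorname{artanh}(a^{-2}).$$

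In elliptic coordinates $(\xi,\vartheta)$, the function $\cosh k(\xi+i\vartheta)$ is a holomorphic polynomial of degree $k$. It shows that the conjugation map $\phi\mapsto\psi$ acts by

$$\cos k\vartheta\mapsto\tanh z\,\sin k\vartheta,\qquad\sin k\vartheta\mapsto-\coth z\,\cos k\vartheta .$$

Both hyperbolic factors equal $1$ when $a=1$.

Thus the frequency-$k$ part of (22) is a closed, trace-free $4\times4$ system. Let $\mathcal S_k(t)$ be its propagator from time $0$, so that $\det\mathcal S_k=1$. For large $t$, in the basis $\cos k\vartheta,\sin k\vartheta$,

$$
\phi_c'=(\omega\coth z-k\gamma')\phi_s-\lambda\rho_c,\qquad \phi_s'=(k\gamma'-\omega\tanh z)\phi_c-\lambda\rho_s. \tag{23}
$$

**Growth.** Put $\Sigma=a^2+a^{-2}$. The conservation laws read $\omega=2\alpha'+\Sigma\gamma'$ and $\ell=\Sigma\alpha'+2\gamma'$. Hence

$$\gamma'=\omega a^{-2}+O(a^{-4}).$$

By (21), $a=a_*t+O(1)$ for some $a_*>0$, and $\lambda=O(t^{-4})$.

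Let $t_k=2\sqrt k/a_*$. For large $k$, on $[t_k,2t_k]$ we have

$$\tfrac1{20}\le z\le1,\qquad k\gamma'=\omega z+O(k^{-1}),\qquad\lambda=O(k^{-2}).$$

On this range, $\coth z-z$ and $z-\tanh z$ are bounded below by a positive constant. Define

$$\mathcal Q=\operatorname{sgn}(\omega)\,\phi_c\phi_s-k^{-3}|\rho|^2,$$

where $|\phi|$ and $|\rho|$ denote the norms of the coefficient vectors. By (22), $(|\rho|^2)'\le Ck|\phi||\rho|$. Together with (23), this gives

$$\mathcal Q'\ge c|\phi|^2-Ck^{-2}|\phi||\rho|.$$

While $\mathcal Q>0$, we have $|\rho|\le k^{3/2}|\phi|$, and so $\mathcal Q'\ge\frac c2|\phi|^2\ge c\mathcal Q$. Starting at $t_k$ with $\phi=(1,\operatorname{sgn}\omega)$ and $\rho=0$, we obtain

$$\|\mathcal S_k(2t_k)\mathcal S_k(t_k)^{-1}\|\ge e^{c'\sqrt k}.$$

A $4\times4$ matrix of determinant $1$ satisfies $\|\mathcal S^{-1}\|\le\|\mathcal S\|^3$. Therefore

$$\max_{0\le t\le2t_k}\|\mathcal S_k(t)\|\ge e^{c'\sqrt k/4}. \tag{24}$$

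**Contradiction with (6).** Take unit initial values $(\phi,\rho)$ of frequency $k$. Let $g_0$ be $k^{-1}$ times the gradient of the harmonic extension of $\rho$ to $B$. Let $\Phi$ be the harmonic polynomial on $A(0)B$ with boundary values $\phi$. For small $s$, the data

$$X_0=A(0)\exp(sg_0),\qquad X_1=A'(0)A(0)^{-1}X_0+s\nabla\Phi(X_0)$$

are admissible, where $\exp$ denotes the flow. By the maximum principle and Markov's inequality, their $s$-derivatives at $0$ have $C^m$ norm bounded by a fixed power of $k$.

Fix $k$. By (3) and compactness, the difference quotients of the solutions converge along a sequence $s\to0$, locally in time, to a solution of the linearised problem with these initial values.

If (6) held, $Ag$ and $(Ag)_t$ would be bounded by a fixed power of $k$ on $[0,2t_k]$. So would $\rho$ and $\nabla\phi=A^TAg_t$. This contradicts (24) for large $k$. ∎
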